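\documentclass[reqno,12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{paralist}
\usepackage{tabularx,booktabs}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[The]{Definition}
\newtheorem{Rem}[The]{Remark}
\newtheorem{Result}{Main Result}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\title[Parallel transport across the cut locus]{Parallel transport across the cut locus and the problem of Ambrose}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Data transported along the characteristics of a Hamilton--Jacobi equation reach a singular point from several directions. We study when they can be continued across the singular set. Consider a Tonelli Hamiltonian at a supercritical level and a complete, possibly nonlinear, connection. We prove that if the curvature vanishes along the lifts of the characteristics issuing from one point, up to their first conjugate points, then the initial value extends to a parallel section over the universal cover. Nothing is assumed about the cut locus.

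This solves, in every dimension, a problem posed by Ambrose in 1956: a complete simply connected smooth Riemannian manifold is determined by the parallel translation of its curvature along the unbroken geodesics from one point. We also obtain a Finsler version, a form of the Ambrose--Singer theorem that uses only geodesics, and a removability theorem for the singular set of a viscosity solution.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A viscosity solution of a convex Hamilton--Jacobi equation is swept out by characteristics, which stop being optimal at the cut locus. There are two basic questions about this set. The first is how it evolves. This is the subject of the theory of propagation of singularities \cite{AC,CCF,CH}, in which Cannarsa, Cheng, Hong and Wang \cite{CCHW} proved that no generalized characteristic of a weak KAM solution ever leaves the cut locus. The second is whether this persistent set obstructs constructions made along characteristics. An object transported along them has, a priori, several values at a singular point, and one wants to know when it is in fact single valued and smooth. The present paper deals with the second question, whose best known instance is a problem of Ambrose.

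Throughout, $M$ is a connected manifold of dimension $n$ without boundary, and manifolds, metrics and connections are of class $C^\infty$. The Hamiltonian $H\in C^\infty(T^*M)$ satisfies:
\begin{enumerate}[(H1)]
\item $H_{pp}>0$, and $H$ is superlinear on each fiber;
\item $H(x,0)<0$ for all $x\in M$.
\end{enumerate}
On a closed manifold, any level above Ma\~n\'e's critical value is reduced to (H2) by subtracting a smooth strict subsolution. Up to reparametrization, the characteristics of
\begin{equation}\label{eq:HJ}\tag{HJ}
H(x,D\phi(x))=0
\end{equation}
are the geodesics of the possibly nonreversible Finsler metric
\[
\sigma(x,v)=\max\{\langle p,v\rangle: H(x,p)\leqslant0\}.
\]
The Riemannian case is $H=\frac12(|p|^2-1)$. Our arguments use only $\sigma$, so they apply to every smooth strongly convex Finsler metric.

\subsection{The problem of Ambrose}

Let $M$ and $\bar M$ be complete connected Riemannian manifolds and $I:T_oM\to T_{\bar o}\bar M$ a linear isometry. To a geodesic $\gamma$ from $o$ corresponds the geodesic $\bar\gamma$ from $\bar o$ with initial velocity $I\dot\gamma(0)$. Parallel translation along these two curves turns $I$ into isometries $I_t:T_{\gamma(t)}M\to T_{\bar\gamma(t)}\bar M$. If all the maps $I_t$ preserve curvature, then by Cartan's lemma $\exp_{\bar o}\circ I\circ\exp_o^{-1}$ is a local isometry off the cut locus of $o$. For simply connected manifolds, Ambrose \cite{Ambrose} obtained a global isometry by imposing the same condition along \emph{broken} geodesics (see also \cite{Hicks}). He asked whether unbroken geodesics are enough. The affirmative statement is also known as the Ambrose conjecture.

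For real analytic metrics it follows by analytic continuation. In the smooth case the difficulty is the cut locus, which can be very irregular. Hebda \cite{Hebda87} related the problem to the structure of this set, and the case of surfaces was settled by Hebda \cite{Hebda94} and Itoh \cite{Itoh} through the finiteness of its length. That finiteness theorem was later extended to all dimensions by Itoh and Tanaka \cite{IT}, and to Hamilton--Jacobi equations by Li and Nirenberg \cite{LN}. Hebda \cite{Hebda10} answered Ambrose's question for generic metrics, and Angulo \cite{Angulo} gave a different proof for generic metrics in dimension three. To our knowledge, the problem has remained open for general smooth metrics in every dimension $n\geqslant3$.

We give an affirmative answer under a weaker hypothesis. Only radial planes are needed, and only up to the first conjugate point.

\begin{Result}
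Let $M$ and $\bar M$ be complete, with $M$ simply connected. Suppose that, for every unit speed geodesic $\gamma$ from $o$ and every $t$ less than its first conjugate time, $I_t$ preserves the sectional curvature of the planes containing $\dot\gamma(t)$. Then there is a Riemannian covering $f:M\to\bar M$ with $f(o)=\bar o$ and $df_o=I$. If $\bar M$ is also simply connected, $f$ is an isometry. (Theorem \ref{thm:Ambrose})
\end{Result}

\subsection{A Frobenius theorem along characteristics}

Local isometries are the solutions of an overdetermined system
\begin{equation}\label{eq:PS}\tag{PS}
\partial_is(x)=\Gamma_i(x,s(x)),\qquad i=1,\dots,n,
\end{equation}
in which the unknown $s$ is the $1$-jet of the map. Invariantly, \eqref{eq:PS} is the equation for the parallel sections of a connection on a submersion $\pi:Q\to M$. The connection is \emph{complete} if every piecewise smooth path has a horizontal lift from each point above its origin. Let $Z\subset Q$ be the closed set where the curvature vanishes. The Frobenius theorem treats the case $Z=Q$. Here $Z$ may have empty interior.

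\begin{Result}
Suppose $\sigma$ is forward complete, the connection is complete, and $z_0\in\pi^{-1}(o)$. Assume that the horizontal lift from $z_0$ of each characteristic from $o$ stays in $Z$ until the first conjugate time. Then $z_0$ lies on an integral manifold of the connection which covers $M$. In particular, if $M$ is simply connected, there is a global parallel section through $z_0$. (Theorem \ref{thm:Frobenius})
\end{Result}

The first conjugate time cannot be replaced by the cut time in the covering statement (Remark \ref{rem:example}).

\subsection{Removable singularities}

If only the calibrated curves of a viscosity solution $\phi$ are used, a jump can occur, and we identify where it first appears. Call $q$ a \emph{head-on point} if the set $D^*\phi(q)$ of reachable gradients is $\{p,-\lambda p\}$ for some $p$ and some $\lambda>0$.

\begin{Result}
Let $\phi$ be a viscosity solution of \eqref{eq:HJ}, and let $r_0<r_1<r_2$ with $\{r_0\leqslant\phi\leqslant r_2\}$ compact. Let $s$ be a parallel section of a complete connection over $\{r_0<\phi<r_1\}$, whose transport along calibrated curves stays in $Z$. If $\{r_1\leqslant\phi<r_2\}$ contains no head-on point, then $s$ extends to a smooth parallel section over $\{r_0<\phi<r_2\}$. (Theorem \ref{thm:removable})
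\end{Result}

At a head-on point $0\in D^+\phi(q)$. If $H(q,\cdot)$ is minimal at $p=0$, as for Riemannian and mechanical systems, such a point is therefore a rest point of the equation of strict singular characteristics studied in \cite{CCHW}. For these systems the first jump can only be born at a rest point of the singular dynamics.

\subsection{Finsler isometries and holonomy}

The freedom to choose the connection independently of $H$ gives two more applications.

\begin{Result}
\hfill
\begin{enumerate}[(1)]
\item A closed simply connected Finsler manifold is determined, among such manifolds, by the pullback of its metric under the exponential map at one point. (Theorem \ref{thm:Finsler})
\item The holonomy algebra of a principal connection over a forward complete manifold is generated by the curvature transported along the geodesics from one point, before their first conjugate points. (Theorem \ref{thm:holonomy})
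\end{enumerate}
\end{Result}

\subsection{Method of proof}

We do not analyze the structure of the cut locus, nor do we follow singular characteristics. We work on the maximal integral manifold through $z_0$ and show that it is complete. There, characteristics carrying different values do not meet, so we only have to cross points $q$ at which all incoming values agree.

Near such a point we compare two transports. Transport along Euclidean rays from $q$ gives a smooth section, whose failure to be parallel is bounded by the curvature on it. Transport along characteristics may be discontinuous, but it lands in $Z$, and this bounds the same curvature by the failure to be parallel. The two estimates form a contraction on any small set which is both star-shaped about $q$ and invariant under backward characteristics. Proposition \ref{pro:star} constructs such a set at an arbitrary point, singular or not.

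The first estimate is the classical computation behind Cartan's lemma. The use of integral manifolds for theorems of Cartan--Ambrose--Hicks type is also classical (compare \cite{BH,PR}), and common coverings of $M$ and $\bar M$ are constructed in \cite{ONeill,Angulo}. The new ingredients are the contraction argument, the set on which it runs, and the reduction of completeness to this local step.

\medskip

Section 2 recalls the facts we need about geodesics, viscosity solutions and connections. Section 3 proves the local extension theorem. Main Results 2 and 3 are deduced from it in Section 4, and Main Results 1 and 4 in Section 5.

\section{Preliminaries}

\begin{table}[h]
\caption{Notation}
\begin{tabularx}{\textwidth}{p{0.18\textwidth}X}
\toprule
$d$ & the possibly asymmetric distance of $\sigma$\\
$B(x,\eps)$ & the forward ball $\{x':d(x,x')<\eps\}$\\
$|\cdot|$, $\BB_\rho$ & the Euclidean norm and the ball $\{|x|<\rho\}$ in a chart\\
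$\xi_{x,x'}$ & the minimizing geodesic from $x$ to a nearby point $x'$\\
$D_o$ & the set of vectors of $T_oM$ before the first conjugate locus\\
$Z$ & the zero set of the curvature in $Q$\\
$\LL$ & the set of integrable points of $Q$, with the leaf topology\\
\bottomrule
\end{tabularx}
\end{table}

Curves are piecewise smooth, and length means $\sigma$-length unless we call it Euclidean. The length of a horizontal curve is that of its projection.

\subsection{Geodesics}

The metric is \emph{forward complete} if its geodesics are defined for all positive times. The next proposition does not assume this.

\begin{Pro}[see \cite{BCS}, Chapters 5--7]\label{pro:geo}
Let $\sigma$ be a Finsler metric on a connected manifold.
\begin{enumerate}[\rm (1)]
\item The map $\exp_o$ is $C^1$ on its open domain, and its differential at $0$ is the identity.
\item Suppose a unit speed curve $c:[0,l]\to M$ minimizes length among uniformly close curves with the same endpoints. Then $c$ is a geodesic with no conjugate time in $(0,l)$.
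\item Suppose all unit speed geodesics from $o$ are defined on $[0,r)$. Then each point of $B(o,r)$ is reached from $o$ by a minimizing geodesic. In particular, $\{d(o,\cdot)\leqslant t\}$ is compact for $t<r$.
\item Fix a chart centered at $q$. There are a neighborhood $V$ of $q$ and constants $a,\eps_0>0$ with the following properties. Any $x,x'\in V$ are joined by a unique minimizing geodesic $\xi_{x,x'}$. It lies in the chart, and its Euclidean length $\ell$ satisfies
\begin{equation}\label{eq:compare}
4a\,\ell\leqslant d(x,x')\leqslant a^{-1}|x-x'|.
\end{equation}
The function $d$ is smooth on $V\times V$ off the diagonal. For $x\in V$ and $\eps\leqslant\eps_0$, $\exp_x$ is a homeomorphism from $\{\sigma(x,\cdot)<\eps\}$ onto $B(x,\eps)$, and this ball is a relatively compact convex subset of the chart.
\end{enumerate}
\end{Pro}

Statement (3) is what the usual proof of the Hopf--Rinow theorem gives. Convexity in (4), and everywhere below, is meant in the Euclidean sense. It holds because, for $v$ in the indicatrix, $\eps^{-1}(\exp_x(\eps v)-x)$ is smooth in $(x,v,\eps)$ up to $\eps=0$, where it equals $v$. Rescaled small spheres are thus $C^2$-close to the indicatrix, which is strongly convex.

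For forward complete $\sigma$ we set
\[
D_o=\{v\in T_oM:\ d(\exp_o)_{tv}\text{ is invertible for all }t\in[0,1]\}.
\]
This set is open and star-shaped. By (2) and (3), $\exp_o(D_o)$ is dense in $M$.

\subsection{Viscosity solutions}

Let $\phi$ be a viscosity solution of \eqref{eq:HJ} on $M$. It is locally semiconcave. The set $D^*\phi(x)$ consists of the limits of $D\phi(x_k)$ along points of differentiability $x_k\to x$, and its convex hull is the superdifferential $D^+\phi(x)$. A unit speed geodesic $\gamma$ is \emph{calibrated} if $\phi(\gamma(t))-t$ is constant.

\begin{Pro}[see \cite{CS,FS,Rifford}]\label{pro:visc}
One has $\phi(x')-\phi(x)\leqslant d(x,x')$ for all $x,x'$. Each point $x$ is the final point of a calibrated geodesic, and the final momenta $\sigma_v(x,\dot\gamma)$ of these geodesics are exactly the elements of $D^*\phi(x)\subset\{H(x,\cdot)=0\}$. A calibrated geodesic can be continued backward as a calibrated geodesic for as long as it stays in a compact set.
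\end{Pro}

\subsection{Connections and leaves}

Let $\pi:Q\to M$ be a surjective submersion. A \emph{connection} is a smooth distribution complementary to $\ker d\pi$, and curves tangent to it are called horizontal. \emph{All connections below are complete.} In coordinates $(x,\zeta)$ with $\pi(x,\zeta)=x$, the distribution is spanned by vector fields
\[
X_i=\partial_{x^i}+\Gamma_i(x,\zeta)\cdot\partial_\zeta,\qquad i=1,\dots,n,
\]
and its curvature $R=(R_{ij})$ is given by
\[
[X_i,X_j]=R_{ij}\cdot\partial_\zeta,\qquad R_{ij}=X_i\Gamma_j-X_j\Gamma_i .
\]
The closed set $Z=\{R=0\}$ does not depend on the coordinates. A smooth section over an open set is \emph{parallel} if it satisfies \eqref{eq:PS}. Its graph then lies in $Z$. By uniqueness of horizontal lifts, two parallel sections over a connected open set coincide as soon as they agree at one point.

\begin{defn}
A point of $Q$ is \emph{integrable} if it lies on the graph of a local parallel section. These graphs form a basis of a topology on the set $\LL\subset Z$ of integrable points. The connected components of $\LL$ are the \emph{leaves}.
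\end{defn}

The inclusion $\LL\to Q$ is continuous, so $\LL$ is Hausdorff. Each leaf $N$ is a manifold, and $\pi:N\to M$ is a local diffeomorphism. A horizontal curve through an integrable point stays in the graph of a parallel section for nearby times, on both sides.

\begin{Lem}\label{lem:boundary}
Let $B$ be an open convex set, relatively compact in a chart of $M$, and let $s$ be a parallel section over $B$. Then $s$ extends continuously to $\overline B$, as a map into $Q$. For $q\in\overline B$ and $x\in B$, the lift from $s(q)$ of the straight segment $[q,x]$ ends at $s(x)$.
\end{Lem}

\begin{proof}
Fix $x_0\in B$. The endpoint of the lift of $[x_0,x]$ from $s(x_0)$ exists for all $x\in\overline B$ by completeness. It depends continuously on $x$ and equals $s(x)$ for $x\in B$. This is the extension. The last assertion is clear for $q\in B$, and follows for $q\in\overline B$ by continuous dependence.
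\end{proof}

\section{Local extension across a singular point}

In this section we fix $z\in Q$ and put $q=\pi(z)$. We fix a chart $x$ centered at $q$, with $V,a,\eps_0$ as in Proposition \ref{pro:geo} (4), and complete it to coordinates $(x,\zeta)$ centered at $z$. Sections are identified with their $\zeta$-components, and repeated indices are summed.

\subsection{The radial section}

For small $x$, let $s(x)$ be the endpoint of the lift from $z$ of the segment $[0,x]$. This \emph{radial section} is smooth, by smooth dependence on parameters. Its failure to be parallel is measured by
\[
\theta_i(x)=\partial_is(x)-\Gamma_i(x,s(x)),\qquad \theta=(\theta_1,\dots,\theta_n).
\]

\begin{Lem}\label{lem:two}
There are $C,\rho_0>0$ such that $s$ is defined on $\BB_{\rho_0}$, $R(\cdot,s(\cdot))$ is bounded there, and the following hold.
\begin{enumerate}[\rm (1)]
\item For $x\in\BB_{\rho_0}$,
\[
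|\theta(x)|\leqslant C|x|\max_{0\leqslant t\leqslant1}|R(tx,s(tx))|.
\]
\item Let $\xi:[0,1]\to\BB_{\rho_0}$ have Euclidean length $\ell\leqslant\rho_0$ and end at $x$. If its lift from $s(\xi(0))$ ends in $Z$, then
\[
|R(x,s(x))|\leqslant C\ell\max_{0\leqslant t\leqslant1}|\theta(\xi(t))|.
\]
\end{enumerate}
\end{Lem}

\begin{proof}
For small $\rho_0$, the graph of $s$ and all the lifts in (2) stay in a fixed compact coordinate box. On this box $\Gamma$, $R$ and their first derivatives are bounded.

(1) Since $s$ is horizontal along rays, $x^i\theta_i=0$. Differentiation gives $x^i\partial_j\theta_i=-\theta_j$. From $\partial_is=\Gamma_i+\theta_i$ we also get
\[
\partial_i\theta_j-\partial_j\theta_i=-R_{ij}+(\partial_\zeta\Gamma_i)\theta_j-(\partial_\zeta\Gamma_j)\theta_i,
\]
where the coefficients are evaluated on the graph of $s$. Contracting with $x^i$,
\[
x^i\partial_i\theta_j+\theta_j=-x^iR_{ij}+x^i(\partial_\zeta\Gamma_i)\theta_j .
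\]
Thus $h_j(t)=t\,\theta_j(tx)$ satisfies $h_j(0)=0$ and
\[
\dot h_j=x^i\,\partial_\zeta\Gamma_i(tx,s(tx))\,h_j-t\,x^iR_{ij}(tx,s(tx)).
\]
Gronwall's inequality gives (1).

(2) Let $(\xi,\zeta)$ be the lift. The difference $e=s(\xi)-\zeta$ vanishes at $t=0$, and
\[
\dot e=\dot\xi^i\big(\theta_i(\xi)+\Gamma_i(\xi,s(\xi))-\Gamma_i(\xi,\zeta)\big).
\]
Hence $|e(1)|\leqslant C'\ell\max|\theta(\xi)|$, again by Gronwall's inequality. Since $R(x,\zeta(1))=0$ and $R$ is Lipschitz, (2) follows.
\end{proof}

We now fix $\rho\in(0,\rho_0]$ with $C^2\rho^2\leqslant\frac12$.

\begin{Pro}\label{pro:contraction}
Let $U\subset\BB_\rho$ be open and star-shaped about $0$. Suppose each $x\in U$ is the final point of a curve $\xi$ in $U$, possibly constant, which has Euclidean length at most $\rho$ and whose lift from $s(\xi(0))$ ends in $Z$. Then $s$ is parallel on $U$.
\end{Pro}

\begin{proof}
Let $\kappa=\sup_{x\in U}|R(x,s(x))|<\infty$. As $U$ is star-shaped, Lemma \ref{lem:two} (1) gives $\sup_U|\theta|\leqslant C\rho\kappa$. As the curves $\xi$ lie in $U$, Lemma \ref{lem:two} (2) then gives $\kappa\leqslant C^2\rho^2\kappa\leqslant\kappa/2$. So $\kappa=0$, and $\theta=0$ on $U$.
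\end{proof}

\subsection{Star-shaped backward invariant sets}

Let $S\subset M$ be compact, and set
\[
u(x)=\min_{w\in S}d(w,x),\qquad S_x=\{w\in S:d(w,x)=u(x)\}.
\]
Off $S$, the function $u$ is a viscosity solution of \eqref{eq:HJ}. Suppose $u(q)=\eps>0$. By \eqref{eq:compare}, there are $C_1>0$ and $\eps(z)\in(0,\eps_0]$, independent of $S$, such that the following holds if $\eps\leqslant\eps(z)$. For $|x|\leqslant\eps$ and $w\in S_x$, the geodesic $\xi_{w,x}$ has Euclidean length at most $C_1\eps\leqslant\rho$, and both this geodesic and $B(w,\eps)$ lie in $\BB_{C_1\eps}\Subset V\cap\BB_\rho$.

We assume $\eps\leqslant\eps(z)$ and put
\[
W=\bigcup_{w\in S_q}B(w,\eps).
\]
Each of these balls is convex and has $q=0$ on its boundary. Hence $W\cup\{0\}$ is star-shaped about $0$.

\begin{Pro}\label{pro:star}
For every $\eta\in(0,\eps)$ there is an open set $U_0$ with $0\in U_0\subset\BB_\eta$ such that
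\begin{enumerate}[\rm (1)]
\item $U=W\cup U_0$ is star-shaped about $0$;
\item for all $x\in U_0$ and $w\in S_x$, the geodesic $\xi_{w,x}$ lies in $U$.
\end{enumerate}
\end{Pro}

\begin{proof}
Write $p(w,x)$ for the differential of $d(w,\cdot)$ at $x$, and let $K=\{p(w,0):w\in S_q\}$. If $x_k\to0$ and $w_k\in S_{x_k}$, then all limit points of $w_k$ belong to $S_q$. So we can choose $\delta\in(0,\eta)$ such that $\overline{\BB}_\delta\cap S=\varnothing$ and, for $|x|\leqslant\delta$,
\begin{align}
|p(w,x)-p(w,0)|&<a\qquad\text{for all }w\in S_q,\label{eq:p1}\\
\operatorname{dist}(p(w,x),K)&<a\qquad\text{for all }w\in S_x.\label{eq:p2}
\end{align}
Define
\[
\psi(x)=u(x)-\eps+3a|x|,\qquad U_0=\{x:|x|<b/a,\ \psi(x)<b\},
\]
where $b\in(0,a\delta)$ will be taken small. Then $U_0$ is open and $0\in U_0\subset\BB_\delta$.

(1) Let $\omega$ be a Euclidean unit vector. We distinguish two cases.

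Suppose $\langle p(w,0),\omega\rangle\leqslant-a$ for some $w\in S_q$. By \eqref{eq:p1}, the function $t\mapsto d(w,t\omega)$ is strictly decreasing on $[0,\delta]$. Hence $t\omega\in W$ for $0<t\leqslant\delta$.

Suppose instead that $\langle p,\omega\rangle>-a$ for all $p\in K$. Let $t\in(0,\delta)$ be a point of differentiability of the Lipschitz function $t\mapsto u(t\omega)$, and let $w\in S_{t\omega}$. The function $d(w,\cdot)$ touches $u$ from above at $t\omega$, so by \eqref{eq:p2}
\[
\frac{d}{dt}u(t\omega)=\langle p(w,t\omega),\omega\rangle>-2a .
\]
Hence $t\mapsto\psi(t\omega)$ is increasing on $[0,\delta]$.

In either case, if $t\omega\in U_0$ then $[0,t\omega]\subset W\cup U_0$. Since $W\cup\{0\}$ is star-shaped, (1) follows.

(2) Let $x\in U_0$ and $w\in S_x$, and let $x'$ be a point of $\xi_{w,x}$. By \eqref{eq:compare},
\[
u(x')\leqslant d(w,x')=u(x)-d(x',x)\leqslant u(x)-4a|x-x'|,
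\]
and therefore $\psi(x')\leqslant\psi(x)<b$.

Suppose first that $0<|x'|\leqslant\delta$ and $x'\notin W$. The direction of $x'$ then falls under the second case above, where $\psi$ grows from $\psi(0)=0$ at rate at least $a$. Thus $a|x'|\leqslant\psi(x')<b$, and $x'\in U_0$. Of course $x'=0$ also belongs to $U_0$.

It remains to show that, for small $b$, all such points $x'$ with $|x'|\geqslant\delta$ lie in $W$. Otherwise there are $x_k\to0$, $w_k\in S_{x_k}$ and points $x_k'\notin W$ on $\xi_{w_k,x_k}$ with $|x_k'|\geqslant\delta$. Along a subsequence, $w_k\to w\in S_q$ and $x_k'\to x'\neq0$. Since $W$ is open, $x'\notin W$. But in the limit $d(w,x')+d(x',q)=\eps$, so $x'\in B(w,\eps)\subset W$. This is a contradiction.
\end{proof}

\subsection{The extension theorem}

For a compact set $\Sigma\subset\LL$ we use the above notation with $S=\pi(\Sigma)$, and we put $\Sigma_x=\Sigma\cap\pi^{-1}(S_x)$. By compactness,
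\begin{equation}\label{eq:usc}
\text{each neighborhood of $\Sigma_q$ in $\LL$ contains $\Sigma_x$ for all $x$ near $q$.}
\end{equation}
For $y\in\Sigma_x$, let $T(y,x)$ be the endpoint of the lift from $y$ of $\xi_{\pi(y),x}$.

\begin{The}\label{thm:local}
Let $\Sigma\subset\LL$ be compact, with $u(q)=\eps\in(0,\eps(z)]$. Assume:
\begin{enumerate}[\rm (i)]
\item for each $y\in\Sigma_q$ one has $T(y,q)=z$, and there is a parallel section over $B(\pi(y),\eps)$ through $y$;
\item $T(y,x)\in Z$ for all $x$ near $q$ and all $y\in\Sigma_x$.
\end{enumerate}
Then the radial section $s$ is parallel near $q$, so $z$ is integrable. Moreover, $T(y,x)=s(x)$ for all $x$ near $q$ and all $y\in\Sigma_x$.
\end{The}

\begin{proof}
Let $y\in\Sigma_q$, and let $s_y$ be the section in (i). The geodesic $\xi_{\pi(y),q}$ lies in $B(\pi(y),\eps)$ except for its final point. So the boundary value of $s_y$ at $q$ is $T(y,q)=z$. By Lemma \ref{lem:boundary}, $s_y=s$ on $B(\pi(y),\eps)$.

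It follows that $s$ is parallel on $W$, and that its graph over $W$ is an open neighborhood of $\Sigma_q$ in $\LL$. By \eqref{eq:usc}, there is $\eta\in(0,\eps)$ such that for $|x|<\eta$ the set $\Sigma_x$ lies in this graph and (ii) applies.

Take $U=W\cup U_0\subset\BB_\rho$ from Proposition \ref{pro:star}. We check the hypothesis of Proposition \ref{pro:contraction}. For $x\in W$, use the constant curve. For $x\in U_0$, choose $y\in\Sigma_x$ and use $\xi_{\pi(y),x}$. This curve lies in $U$ and has Euclidean length at most $\rho$. Its lift from $s(\pi(y))=y$ ends at $T(y,x)\in Z$.

Hence $s$ is parallel on $U$. Each of the lifts just considered therefore stays in the graph of $s$, which gives $T(y,x)=s(x)$ for $x\in U_0$ and $y\in\Sigma_x$.
\end{proof}

\section{Global extension of parallel sections}

\subsection{Extension along calibrated curves}

In this subsection $\sigma$ need not be forward complete.

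\begin{The}\label{thm:removable}
Let $\phi$ be a viscosity solution of \eqref{eq:HJ} on $M$, and let $r_0<r_1<r_2$ with $\{r_0\leqslant\phi\leqslant r_2\}$ compact. Write $\Omega_r=\{r_0<\phi<r\}$, and let $s$ be a parallel section over $\Omega_{r_1}$. Assume:
\begin{enumerate}[\rm (i)]
\item for each calibrated geodesic $\gamma:[0,l]\to\Omega_{r_2}$ with $\gamma(0)\in\Omega_{r_1}$, the lift from $s(\gamma(0))$ lies in $Z$;
\item $\{r_1\leqslant\phi<r_2\}$ contains no head-on point.
\end{enumerate}
Then $s$ extends to a parallel section over $\Omega_{r_2}$.
\end{The}

\begin{proof}
For $x\in\Omega_{r_2}$, let $\mathcal J(x)\subset Z$ be the set of endpoints of the lifts in (i) with $\gamma(l)=x$. It is nonempty by Proposition \ref{pro:visc}. If $s$ has a parallel extension to $\Omega_r$, then $\mathcal J(x)=\{s(x)\}$ there, so the extension is unique. Consequently there is a largest $r\in[r_1,r_2]$ such that $s$ extends to $\Omega_r$.

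Suppose $r<r_2$. We will show that $\mathcal J$ is single valued and parallel near each point $q$ of $\{\phi=r\}$. By compactness, these neighborhoods and $\Omega_r$ cover $\Omega_{r'}$ for some $r'>r$, which is a contradiction.

Fix such a $q$ and a chart centered at it. For small $\eps>0$, put $S=\{\phi=r-\eps\}$ and $\Sigma=s(S)$, a compact subset of $\LL$. By Proposition \ref{pro:visc}, for $x$ near $q$ we have
\[
\phi(x)=r-\eps+u(x),\qquad \mathcal J(x)=\{T(y,x):y\in\Sigma_x\}.
\]
By the same proposition, the covectors $p(w,q)$, $w\in S_q$, which are the final momenta of the geodesics $\xi_{w,q}$, are exactly the elements of $D^*\phi(q)$. Also $B(w,\eps)\subset\Omega_r$ for $w\in S_q$. The boundary value at $q$ of the restriction of $s$ to this ball is $z_w=T(s(w),q)$.

We claim that $z_w$ does not depend on $w\in S_q$. Let $p=p(w,q)$ and $p'=p(w',q)$. Both are nonzero by (H2). If $p'$ is not a negative multiple of $p$, there is $\omega$ with $\langle p,\omega\rangle<0$ and $\langle p',\omega\rangle<0$. Then $t\omega\in B(w,\eps)\cap B(w',\eps)$ for small $t>0$, and
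\[
z_w=\lim_{t\to0^+}s(t\omega)=z_{w'}.
\]
If $p'$ is a negative multiple of $p$, then by (ii) there is a third element $p''=p(w'',q)$ of $D^*\phi(q)$. The line $\R p$ meets $\{H(q,\cdot)=0\}$ only at $p$ and $p'$, so $p''\notin\R p$. The first case gives $z_w=z_{w''}=z_{w'}$.

Thus $\mathcal J(q)$ is a single point $z$, which does not depend on $\eps$. Taking $\eps\leqslant\eps(z)$, we can apply Theorem \ref{thm:local}. It shows that $\mathcal J$ is a parallel section near $q$.
\end{proof}

\subsection{Completeness of the leaf}

To pass head-on points we replace the distance function of $M$ by that of a leaf.

\begin{The}\label{thm:Frobenius}
Let $\sigma$ be forward complete, $o\in M$ and $z_0\in\pi^{-1}(o)$. For $v\in T_oM$, let $J(v)$ be the endpoint of the lift from $z_0$ of the geodesic $\exp_o(tv)$, $0\leqslant t\leqslant1$. Assume that
\begin{equation}\label{eq:hyp}
J(v)\in Z\qquad\text{for all }v\in D_o .
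\end{equation}
Then $z_0$ is integrable, and its leaf $N$ is a covering space of $M$ under $\pi$. If $M$ is simply connected, $N$ is the graph of a global parallel section.
\end{The}

\begin{proof}
The map $J:T_oM\to Q$ is continuous and $Z$ is closed. So Proposition \ref{pro:geo} (2) and \eqref{eq:hyp} imply:
\begin{enumerate}[(a)]
\item If a unit speed curve from $o$ minimizes length among uniformly close curves with the same endpoints, then its lift from $z_0$ ends in $Z$.
\end{enumerate}

\emph{Step 1: the leaf.} Apply Proposition \ref{pro:contraction} at $z_0$, with $U$ a small ball $B(o,\eps)$ and with the curves $\xi_{o,x}$. It shows that $z_0$ is integrable. We give its leaf $N$ the metric $\pi^*\sigma$ and write $\varrho=d_N(z_0,\cdot)$. The geodesics of $N$ are horizontal lifts of geodesics of $M$.

The forward existence time of a unit speed geodesic of $N$ from $z_0$ is a positive lower semicontinuous function of its initial velocity. It therefore attains a minimum $r\in(0,\infty]$. By Proposition \ref{pro:geo} (3), the sets $\{\varrho\leqslant t\}$ with $t<r$ are compact in $N$, and hence in $Q$. We deduce:
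\begin{enumerate}[(a)]
\setcounter{enumi}{1}
\item A horizontal curve which starts at $y\in N$ and has length less than $r-\varrho(y)$ is a continuous curve in $N$.
\end{enumerate}
Indeed, such a curve can cease to be a curve in $N$ only by reaching a point which is not integrable. Until then it stays in a fixed compact set $\{\varrho\leqslant t\}$ with $t<r$, so the point reached belongs to $N$ and is integrable.

If $r=\infty$, then (b) says that the local diffeomorphism $\pi:N\to M$ lifts all piecewise smooth paths. It is then a covering, and the theorem follows.

Assume from now on that $r<\infty$. Let $\tilde\gamma:[0,r)\to N$ be a unit speed geodesic from $z_0$ which cannot be continued in $N$. Its projection extends to $[0,r]$, and so does $\tilde\gamma$ as a horizontal curve in $Q$. Put
\[
z=\tilde\gamma(r),\qquad q=\pi(z).
\]
The point $z$ is not integrable, since a parallel section through $z$ would continue $\tilde\gamma$ in $N$. We will contradict this using Theorem \ref{thm:local}. Fix coordinates at $z$ as in Section 3. We record one more consequence of (b):
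\begin{enumerate}[(a)]
\setcounter{enumi}{2}
\item If $y\in N$, $\pi(y)\in V$, $\eps\leqslant\eps_0$ and $\varrho(y)\leqslant r-\eps$, then there is a parallel section over $B(\pi(y),\eps)$ through $y$.
\end{enumerate}
In fact, by (b) the unit speed geodesics of $N$ from $y$ are defined on $[0,\eps)$. So $\exp^N_y\circ(d\pi_y)^{-1}\circ\exp_{\pi(y)}^{-1}$ is a continuous section of $N\to M$ over this ball, and any such section is parallel.

\emph{Step 2: isolation of $z$.} The set
\[
E=\{J(v):\sigma(o,v)\leqslant r\}
\]
is compact in $Q$. It contains $\{\varrho<r\}$, by Proposition \ref{pro:geo} (3). We claim that $z$ is an isolated point of $E\cap\pi^{-1}(q)$.

Let $z_k=J(v_k)\in\pi^{-1}(q)$ converge to $z$, with $r_k=\sigma(o,v_k)\leqslant r$. Passing to a subsequence, we may assume $v_k\to v$. Then $J(v)=z\notin N$, so $\sigma(o,v)=r$. Fix a small $\eps>0$, and let $y_k$ and $y$ be the points at length $\eps$ before the end on the lifted geodesics defining $J(v_k)$ and $J(v)$. Their initial velocities converge and $r_k-\eps\to r-\eps<r$. Hence $y_k\to y$ \emph{in the topology of $N$}.

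By (c), there are parallel sections $s_k$ through $y_k$ and $s_\infty$ through $y$, defined over the convex balls $B_k=B(\pi(y_k),\eps)$ and $B_\infty=B(\pi(y),\eps)$. Following the final arcs of the geodesics, we see that $q$ lies in the closure of each ball, and that the boundary values at $q$ are $z_k$ and $z$ respectively.

The graph of $s_\infty$ is a neighborhood of $y$ in $N$, so it contains $y_k$ for large $k$. Then $s_k=s_\infty$ on the convex set $B_k\cap B_\infty$. This set contains the half-open segment $[\pi(y_k),q)$, and therefore $z_k=z$. This proves the claim.

\emph{Step 3: a local distance function.} Choose open sets $O\Subset O'\Subset Q$ containing $z$ such that
\[
O'\cap E\cap\pi^{-1}(q)=\{z\}.
\]
Choose $0<\eps<\min\{r,\eps(z)\}$ so small that a horizontal curve of length at most $\eps$ lies in $O'$ if it starts in $\overline O$, and lies in $O$ if it ends at $z$. Define
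\[
\Sigma=\{y\in N\cap\overline O:\ \varrho(y)\leqslant r-\eps\},\qquad u(x)=\min_{y\in\Sigma}d(\pi(y),x).
\]
The set $\Sigma$ is compact in $N$. It contains $\tilde\gamma(r-\eps)$, so $u(q)\leqslant\eps$.

Let $y\in\Sigma_q$, and consider the lift from $y$ of $\xi_{\pi(y),q}$. It lies in $O'$. By (b), it lies in $\{\varrho<r\}$, with the possible exception of its endpoint. Hence
\[
T(y,q)\in O'\cap E\cap\pi^{-1}(q)=\{z\}.
\]
Since $z\notin N$, (b) forces $u(q)=\eps$. Together with (c), this verifies hypothesis (i) of Theorem \ref{thm:local}.

As the lift ends at $z$, we also have $y\in O$. Thus $\Sigma_q\subset O$, and by \eqref{eq:usc} $\Sigma_x\subset O$ for all $x$ near $q$.

\emph{Step 4: the characteristics of $u$ come from $o$.} Let $x$ be so close to $q$ that $u(x)>0$ and $\Sigma_x\subset O$, and let $y\in\Sigma_x$. For a short time the lift from $y$ of $\xi_{\pi(y),x}$ stays in $N\cap O$. Its points after $y$ do not belong to $\Sigma$, because their projections are closer to $x$ than $\pi(y)$ is. So $\varrho>r-\eps$ at these points, and $\varrho(y)=r-\eps$ by continuity.

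Let $\tilde c$ be a minimizing geodesic of $N$ from $z_0$ to $y$, followed by this lift. We parametrize $c=\pi\circ\tilde c$ by length on $[0,l]$, where $l=r-\eps+u(x)$. By the previous paragraph, there are $0<t_0<r-\eps<t_1<l$ such that $\tilde c|_{[0,t_1]}$ is a curve in $N$ and
\begin{equation}\label{eq:cross}
\tilde c([t_0,t_1])\subset O,\qquad \varrho(\tilde c(t_0))<r-\eps<\varrho(\tilde c(t_1)).
\end{equation}

Let $c':[0,l]\to M$ be a curve from $o$ to $x$ which is uniformly close to $c$. Since $N\to M$ is a local homeomorphism, $c'|_{[0,t_1]}$ has a lift $\tilde c'$ to $N$ from $z_0$ which is uniformly close to $\tilde c|_{[0,t_1]}$. This lift also satisfies \eqref{eq:cross}. Hence, for some $t\in(t_0,t_1)$, the point $y'=\tilde c'(t)$ lies in $O$ and has $\varrho(y')=r-\eps$. In particular $y'\in\Sigma$, and
\[
\operatorname{length}(c')\geqslant\varrho(y')+d(\pi(y'),x)\geqslant r-\eps+u(x)=\operatorname{length}(c).
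\]
By (a), $T(y,x)=\tilde c(l)\in Z$. This is hypothesis (ii) of Theorem \ref{thm:local}.

That theorem now shows that $z$ is integrable, contrary to Step 1. Hence $r=\infty$.
\end{proof}

\begin{Rem}\label{rem:example}
Minimizing geodesics are not enough for the covering property. Let $M=(\R/2\mathbb Z)\times\R$ be the flat cylinder and $Q=M\times\R$. Take $\Gamma_1=1$ and $\Gamma_2=\beta(\zeta)$, where $\beta$ is smooth and bounded, vanishes on $[-1,1]$, and has $\beta'(2)\neq0$. Then $R_{12}=\beta'(\zeta)$. Start from $o=(0,0)$ with $\zeta=0$. The lifts of minimizing geodesics have $|\zeta|\leqslant1$, so they lie in $Z$. But the lift of the closed geodesic through $o$ reaches $\zeta=2$ and leaves $Z$.

The same example shows that hypothesis (ii) of Theorem \ref{thm:removable} cannot be dropped. For $\phi=d(o,\cdot)$ on $M\setminus\{o\}$, the two values $\zeta=\pm1$ arrive at the head-on point $(1,0)$.
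\end{Rem}

\section{Geometric applications}

\subsection{Continuation of isometries}

In the next statement the Riemannian metric $g$ need not be related to $\sigma$. The symbols $\exp_o$ and $D_o$ refer to $\sigma$.

\begin{Pro}\label{pro:isometry}
Let $(M,\sigma)$ be forward complete and simply connected, $g$ a Riemannian metric on $M$, and $(\bar M,\bar g)$ a complete Riemannian manifold of dimension $n$. If a $C^1$ map $F:D_o\to\bar M$ satisfies $F^*\bar g=\exp_o^*g$, then $F=f\circ\exp_o$ for a local isometry $f:(M,g)\to(\bar M,\bar g)$.
\end{Pro}

\begin{proof}
Let $Q$ be the manifold of triples $(x,\bar x,A)$, where $A:T_xM\to T_{\bar x}\bar M$ is a linear isometry, and let $\pi(x,\bar x,A)=x$. Call a curve in $Q$ horizontal if $\dot{\bar x}=A\dot x$ and $A$ carries parallel vector fields along $x(\cdot)$ to parallel vector fields along $\bar x(\cdot)$. This is the classical connection given by Cartan's development. It is complete, because $\bar x$ and $x$ have the same Riemannian speed, $\bar M$ is complete, and the orthogonal group is compact. Its parallel sections are exactly the $1$-jets $j^1f:x\mapsto(x,f(x),df_x)$ of local isometries.

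Near each $v\in D_o$ the map $\exp_o$ is a $C^1$ diffeomorphism. With the corresponding local inverse, $f_v=F\circ\exp_o^{-1}$ is a $C^1$ local isometry, and it is smooth by the Myers--Steenrod theorem. Put $j(v)=j^1f_v(\exp_ov)$. Locally, $j$ is a parallel section composed with $\exp_o$. Hence $t\mapsto j(tv)$ is the horizontal lift of $\exp_o(tv)$ from $z_0=j(0)$, and it lies in $Z$.

Theorem \ref{thm:Frobenius} gives a global parallel section $j^1f$ through $z_0$. By uniqueness of lifts, $j=j^1f\circ\exp_o$ on $D_o$. In particular $F=f\circ\exp_o$.
\end{proof}

We use the notation $\bar\gamma$ and $I_t$ of Section 1.1.

\begin{The}\label{thm:Ambrose}
Let $(M,g)$ and $(\bar M,\bar g)$ be complete connected Riemannian manifolds of dimension $n$, with $M$ simply connected, and let $I:T_oM\to T_{\bar o}\bar M$ be a linear isometry. Suppose that, for every unit speed geodesic $\gamma$ from $o$ and every $t\geqslant0$ less than its first conjugate time,
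\[
\sec_{\bar g}(I_t\Pi)=\sec_g(\Pi)\qquad\text{for all planes $\Pi\subset T_{\gamma(t)}M$ containing $\dot\gamma(t)$.}
\]
Then there is a Riemannian covering $f:M\to\bar M$ with $f(o)=\bar o$ and $df_o=I$. It is an isometry if $\bar M$ is simply connected.
\end{The}

\begin{proof}
Let $v\in D_o$ and $\gamma(t)=\exp_o(tv)$, $0\leqslant t\leqslant1$. The Jacobi operators along $\gamma$ and $\bar\gamma$ are symmetric, so by polarization $I_t$ conjugates one to the other. Thus $I_t$ carries the Jacobi field $Y$ with $Y(0)=0$, $Y'(0)=w$ to the Jacobi field $\bar Y$ with $\bar Y(0)=0$, $\bar Y'(0)=Iw$. For $F=\exp_{\bar o}\circ I$ we obtain
\[
|dF_v(w)|_{\bar g}=|\bar Y(1)|_{\bar g}=|Y(1)|_g=|d(\exp_o)_v(w)|_g .
\]
Proposition \ref{pro:isometry}, with $\sigma$ the norm of $g$, gives a local isometry $f$ such that $f\circ\exp_o=\exp_{\bar o}\circ I$ on $D_o$. So $f(o)=\bar o$ and $df_o=I$. Since $M$ is complete, $f$ is a covering.
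\end{proof}

\begin{The}\label{thm:Finsler}
Let $(M,\sigma)$ and $(\bar M,\bar\sigma)$ be closed simply connected Finsler manifolds, and $I:T_oM\to T_{\bar o}\bar M$ a linear isomorphism. If $(\exp_{\bar o}\circ I)^*\bar\sigma=\exp_o^*\sigma$ on $D_o$, then there is a Finsler isometry $f:M\to\bar M$ with $f(o)=\bar o$ and $df_o=I$.
\end{The}

\begin{proof}
Let $g$ and $\bar g$ be the Binet--Legendre metrics of $\sigma$ and $\bar\sigma$ \cite{MT}. They are smooth Riemannian metrics, built from the norm on each tangent space in a way that commutes with linear isomorphisms. Hence $F=\exp_{\bar o}\circ I$ satisfies $F^*\bar g=\exp_o^*g$ on $D_o$. By Proposition \ref{pro:isometry}, $F=f\circ\exp_o$ on $D_o$ for a smooth local diffeomorphism $f$. The identity $f^*\bar\sigma=\sigma$ holds over the dense set $\exp_o(D_o)$, and so everywhere. As $M$ is closed and $\bar M$ is simply connected, $f$ is a diffeomorphism.
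\end{proof}

\subsection{Holonomy}

Let $P\to M$ be a principal $G$-bundle with a principal connection, and let $\Theta$ be its curvature form. The Ambrose--Singer theorem \cite{AS} states that the holonomy algebra at $e\in P$ is spanned by the values of $\Theta$ at the endpoints of \emph{all} horizontal curves from $e$.

\begin{The}\label{thm:holonomy}
Let $\sigma$ be forward complete and let $e\in P$ lie above $o$. For $v\in D_o$, let $e_v$ be the endpoint of the lift from $e$ of $\exp_o(tv)$, $0\leqslant t\leqslant1$. Then the holonomy algebra at $e$ is the Lie algebra $\mathfrak k$ generated by the values of $\Theta$ at the points $e_v$, $v\in D_o$.
\end{The}

\begin{proof}
Passing to the universal cover changes neither algebra, so we assume $M$ is simply connected. By the reduction theorem \cite[Chapter II]{KN}, we may replace $P$ by the holonomy bundle of $e$. Then $G$ is the holonomy group, and it is connected. Let $\mathfrak g$ be its Lie algebra, $K$ the connected subgroup with Lie algebra $\mathfrak k$, and $\overline K$ the closure of $K$ in $G$.

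The connection induces a complete connection on $Q=P/\overline K$. Its curvature vanishes at the class of $e'\in P$ exactly when $\Theta_{e'}$ takes values in the Lie algebra of $\overline K$. By Theorem \ref{thm:Frobenius}, there is a global parallel section through the class of $e$. So the holonomy of every loop lies in $\overline K$, that is, $\overline K=G$.

Since $\operatorname{Ad}(K)$ preserves $\mathfrak k$, so does $\operatorname{Ad}(G)$, and $\mathfrak k$ is an ideal. Therefore $K$ acts trivially on $\mathfrak g/\mathfrak k$, and by density so does $G$. It follows that $\Theta$ modulo $\mathfrak k$ descends to a $\mathfrak g/\mathfrak k$-valued $2$-form on $M$. This form vanishes on the dense set $\exp_o(D_o)$, hence everywhere. By the Ambrose--Singer theorem, $\mathfrak g=\mathfrak k$.
\end{proof}

\subsection{Concluding remarks}

The contraction in Proposition \ref{pro:contraction} uses the Lipschitz continuity of the curvature, and Theorem \ref{thm:removable} describes only the first appearance of a jump. This leaves two questions.
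\begin{enumerate}[(A)]
\item Does Theorem \ref{thm:Ambrose} hold for metrics of class $C^2$?
\item In Theorem \ref{thm:removable} without hypothesis (ii), is every point where $\mathcal J$ is multivalued joined to a head-on point by a curve in the singular set? Can this curve be taken to be a strict singular characteristic in the sense of \cite{CCHW}?
\end{enumerate}

\end{document}
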